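# Broadhurst's conjectures on multiple Landen and Watson values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove analogues of Brown's theorem on mixed Tate motives over $\mathbb Z$ for the rings of integers of $\mathbb Q(\sqrt5)$ and $\mathbb Q(\cos\frac{2\pi}7)$. This settles, for motivic periods, Broadhurst's 2015 conjectures on the dimensions of multiple Landen and Watson values, and his two conjectural bases for Landen values. As statements about real numbers, we obtain the corresponding spanning assertions and his conjecture on golden polylogarithm ladders.

## 1. Introduction

Let $\mathcal A\subset(0,1]$ be finite. An *$\mathcal A$-value of weight $n$* is a convergent iterated integral over $[0,1]$ of $n$ forms, each equal to $dx/x$ or to $z\,dx/(1-zx)$ with $z\in\mathcal A$. The $\{z\}$-values are the numbers
$$\mathrm{Li}_{k_1,\dots,k_r}(z)=\sum_{n_1>\dots>n_r>0}\frac{z^{n_1}}{n_1^{k_1}\cdots n_r^{k_r}}.$$
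Put $\rho=(\sqrt5-1)/2$, $\gamma=2\sin(\pi/14)$, and
$$z_1=\gamma^2,\qquad z_2=\frac{\gamma}{1+\gamma},\qquad z_3=\frac{\gamma^2}{1-\gamma},\qquad z_4=\gamma .$$
*Multiple Landen values* (MLVs) are the $\{1,\rho,\rho^2\}$-values. *Multiple Watson values* (MWVs) are the $\{1,z_1,z_2,z_3,z_4\}$-values.

Broadhurst conjectured that the dimensions for MLVs are the tribonacci numbers, with bases $\mathrm{Li}_{\mathbf k}(\rho)$ and $\mathrm{Li}_{\mathbf k}(\rho^2)$, where all $k_i\le3$ [B1, Conjectures 1–4]. Following a suggestion of Deligne, he conjectured that the dimensions for MWVs are generated by $1/(1-2t-t^2-t^3)$ [B2, Conjecture 1].

### Previous results

- Broadhurst tested these conjectures numerically up to weight 8 for MLVs and weight 5 for MWVs. He proved that multiple zeta values and $\{\rho^2\}$-values reduce to $\{\rho\}$-values in weights below 8 [B1, Theorem 3].
- The upper bounds on the dimensions follow from Deligne–Goncharov [DG].
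- Au [Au] proved that MLVs are cyclotomic multiple zeta values of level 5.
- Generation of mixed Tate motives by a fundamental groupoid is known over $\mathbb Z$ (Brown [Br]) and for certain cyclotomic rings (Deligne [D2], Hirose [H]). Cao and Furusho [CF] construct Hopf subalgebras over real cyclotomic fields.

I know of no earlier generation theorem of this kind for the ring of integers of a totally real field other than $\mathbb Q$.

### New results

Let $p\in\{5,7\}$, $\zeta=e^{2\pi i/p}$, $E=\mathbb Q(\zeta)\cap\mathbb R$ and $d=[E:\mathbb Q]$. The ring of integers of $E$ is $\mathcal O=\mathbb Z[\eta]$, where $\eta=\rho$ or $\gamma$ respectively. Let $\mathcal H_n$ be the space of all real effective motivic periods of weight $n$ over $\mathcal O$ (see §2). Define
$$\sum_{n\ge0} D_nt^n=\frac1{1-(d-1)t-t^2-t^3}.$$

**Theorem A** ($p=5$). *Let $z=\rho$ or $\rho^2$. The $D_n$ elements $\mathrm{Li}^{\mathfrak m}_{k_1,\dots,k_r}(z)$ of weight $n$ with all $k_i\in\{1,2,3\}$ form a basis of $\mathcal H_n$. Every motivic MLV is a linear combination of them, with rational coefficients whose denominators are prime to 5.*

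**Theorem B** ($p=7$). *The motivic MWVs of weight $n$ span $\mathcal H_n$, and $\dim\mathcal H_n=D_n$. The motivic $\{z_2,z_3\}$-values already span.*

In each case a single path torsor generates the Tannakian category $\mathrm{MT}(\mathcal O)$.

**Corollary C.** *The following statements about real numbers hold in every weight.*

1. *Every MLV, and in particular every multiple zeta value, is a $\mathbb Z_{(5)}$-linear combination of the $\mathrm{Li}_{\mathbf k}(\rho)$ of the same weight with all $k_i\le3$. The same holds with $\rho^2$ in place of $\rho$.*
2. *The six ladders of Landen, Coxeter and Lewin are rational combinations of $\{\rho\}$-values, as conjectured in [B1, §5].*
3. *So are the deformed Apéry-like series $\sum_{k\ge1}(-1)^k\,\partial_x^n\big[x^{-s}\binom{2x}{x}^{-1}\big]_{x=k}$, for $s\ge2$ and $n\ge0$.*
4. *The values for the alphabets $\{1,1-z_1,\dots,1-z_4\}$ and $\{1,z_2,1-z_2,z_4,1-z_4\}$ are rational combinations of MWVs. This is the first assertion of [B2, Conjecture 2].*

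As in Brown's theorem, linear independence is proved for motivic periods. For the real numbers it would follow from the period conjecture. I do not treat [B1, Conjecture 5] or the second assertion of [B2, Conjecture 2].

### Method

There is a parallel in the work of Sun and Zhou [SZ] on the exceptional unit $e^{\pi i/3}$, a root of $t(1-t)=1$. They transfer their integrals to the single path from $0$ to this point and then apply Möbius functional equations, weight by weight, up to weight 8. Further explicit descents of this kind appear in [GD].

We also reduce to one path, ending at a real exceptional unit. We then apply the Möbius symmetries to the *Galois cocycle of the path modulo $p$*. Only weights at most 3 have to be computed, because three or four Galois elements then produce enough independent vectors in every weight.

The idea that the Galois action degenerates modulo a prime to left multiplication is Deligne's [D2]. Generating all weights from finitely many pro-$p$ Galois elements goes back to Ihara and Sharifi [Sh].

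## 2. Motivic preliminaries

Paths are composed from right to left. Let $C=\mathbb P^1\setminus\Sigma$ with $\infty\in\Sigma\subset\mathbb P^1(E)$. Call $C$ *good* if the points of $\Sigma$ stay distinct modulo every prime. A *good base point* is either an $E$-point that avoids $\Sigma$ modulo every prime, or a tangent vector at a point of $\Sigma$ that is finite and nonzero modulo every prime.

We use the following standard facts [DG, §§1–5; D1, §15].

**(F1)** The category $\mathrm{MT}(E)$ has a Betti fibre functor $M_B$ and a graded fibre functor $M_{dR}$, both over $\mathbb Q$. The absolute Galois group $G_E$ acts on $M_B\otimes\mathbb Q_p$ by tensor automorphisms.

An object lies in $\mathrm{MT}(\mathcal O)$ exactly when all its subquotients that extend $\mathbb Q(j)$ by $\mathbb Q(j+1)$ have classes in $\mathcal O^\times\otimes\mathbb Q$. The Tannakian group of $\mathrm{MT}(\mathcal O)$ is $\mathbb G_m\ltimes\mathcal U$. The Lie algebra of $\mathcal U$ is free, with $d-1$ generators in degree 1 and $d$ generators in each odd degree $\ge3$.

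**(F2)** Let $I$ denote the augmentation ideal of the fundamental group. For two $E$-rational base points, $\mathbb Q[\text{paths}]/I^{n+1}$ is the Betti realization of an object $P_n$ of $\mathrm{MT}(E)$. It lies in $\mathrm{MT}(\mathcal O)$ if $C$ and the base points are good.

The space $(P_n)_{dR}$ consists of noncommutative polynomials of degree $\le n$ in letters $e_q$, for $q\in\Sigma\setminus\{\infty\}$. The periods are iterated integrals, and $G_E$ acts as it does on étale paths. Composition of paths and local monodromy are motivic.

A motivic period $[M,v,f]$, with $v\in M_B$ and $f\in M_{dR}^\vee$, is the function $\sigma\mapsto f(\sigma v)$ on the scheme of tensor isomorphisms from $B$ to $dR$. Call it *real and effective of weight $n$* if:

- $M_{dR}$ lies in degrees $\ge0$;
- $v$ is fixed by complex conjugation;
- $f$ is supported in degree $n$.

Let $\mathcal H_n$ consist of the linear combinations of such periods that are motivic periods of $\mathrm{MT}(\mathcal O)$.

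For a path $\delta$, the motivic iterated integrals are the $[P_n,\delta,f]$, where $f$ extracts the coefficient of a word. They lie in the spaces $\mathcal H_j$ when $\delta$ is real and all the data are good. In particular, $\mathrm{Li}^{\mathfrak m}_{\mathbf k}(z)$ is $(-1)^r$ times the coefficient of $e_0^{k_1-1}e_1\cdots e_0^{k_r-1}e_1$ for the straight path from $\vec{01}$ to $z$.

Motivic $\mathcal A$-values lie in $\mathcal H_n$ if all differences of elements of $\mathcal A\cup\{0,1\}$ are units. This holds for MLVs, since $1-\rho=\rho^2$, $1-\rho^2=\rho$ and $\rho-\rho^2=\rho^3$. For MWVs it is checked in §6.

Fix a rational tensor isomorphism $\tau:B\to dR$. One exists because torsors under $\mathbb G_m$ and under unipotent groups are trivial. We choose $\tau$ to be the identity on weight-graded pieces and to carry complex conjugation to $-1\in\mathbb G_m$. The latter is possible because all involutions lifting $-1$ are conjugate under the unipotent radical.

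**Lemma 1.** $\dim\mathcal H_n\le D_n$.

*Proof.* Write $\sigma=t\,u\,\tau$, with $t\in\mathbb G_m$ and $u$ unipotent. For a real effective period, $\tau v$ has components only in even degrees $\ge0$. Hence
$$\mathcal H_n\subset t^n\bigoplus_{j\ge0}\mathbb Q[\mathcal U]_{n-2j},\tag{1}$$
where $\mathbb Q[\mathcal U]$ is the graded coordinate ring. By (F1), the dimensions on the right have generating function
$$\frac1{1-t^2}\Big(1-(d-1)t-\frac{d\,t^3}{1-t^2}\Big)^{-1}=\sum_n D_nt^n.\qquad∎$$

For $\xi\in\mathbb Q_p[G_E]$, define
$$\mathrm{ev}_\xi[M,v,f]=f(\tau\xi v).$$
This is a well-defined linear form on motivic periods, since it is a combination of evaluations at the points $\tau g$.

## 3. The Galois action modulo $p$

Let $\Lambda$ be the completed $\mathbb F_p$-group algebra of the pro-$p$ fundamental group of $C$. Its associated graded algebra for the powers of $I$ is the free algebra $T=\mathbb F_p\langle e_q\rangle$, independently of the base point. If a group element is congruent to 1 modulo $I^j$ with $j<p$, its term of degree $j$ is primitive, and so is a Lie polynomial.

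Let $g\in G_E$ fix $\zeta$. For nonzero $x$ fixed by $g$, define $\kappa_g(x)\in\mathbb F_p$ by $g(x^{1/p})=\zeta^{\kappa_g(x)}x^{1/p}$. For a path $\delta$ from $s$ to $t$, put $\phi_\delta=\delta^{-1}g(\delta)$. Then
$$\phi_{\delta'\delta}=(\delta^{-1}\phi_{\delta'}\delta)\,\phi_\delta ,\tag{2}$$
and Kummer theory gives
$$\phi_\delta\equiv1+\sum_q\kappa_g\Big(\frac{t-q}{s-q}\Big)e_q\pmod{I^2}.\tag{3}$$
If an endpoint is tangential at $q$, its difference with $q$ means the tangent vector.

Now take the base point $\vec{01}$. Choose a path $\delta_q$ to a tangential base point at each finite puncture $q$, with $\delta_0$ trivial. Let $y_q$ be the resulting loop around $q$. Let $\delta$ be a path starting at $\vec{01}$.

**Lemma 2.** *Let $1\le k\le3$. Suppose that $\phi_\delta\equiv1+u$ and $\phi_{\delta_q}\equiv1+f_q$ modulo $I^{k+1}$, with $u$ and the $f_q$ of degree $k$. Then $g-1$ maps $\delta I^n$ into $\delta I^{n+k}$. The induced operator on $T$ is*
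$$m\longmapsto um+D(m),$$
*where $D$ is the derivation with $D(e_q)=[e_q,f_q]$.*

*Proof.* We have $g(\delta m)=\delta\,\phi_\delta\,g(m)$ and $g(y_q)=\phi_{\delta_q}^{-1}y_q^{\chi(g)}\phi_{\delta_q}$, where $\chi$ is the cyclotomic character. Since $\chi(g)\equiv1\pmod p$, we have $y_q^{\chi(g)}\equiv y_q\pmod{I^p}$. As $p\ge k+2$, it follows that $g(y_q)-y_q\equiv[e_q,f_q]\pmod{I^{k+2}}$. The lemma follows. ∎

Let $S\subset T$ be the associated graded of the $\mathbb F_p[G_E]$-submodule of $\delta\Lambda$ generated by $\delta$. It contains 1 and is stable under all the operators of Lemma 2.

**Lemma 3.** *Suppose that $\delta$ is real, all the data are good, and $\dim S_n\ge D_n$ for all $n$. Then the motivic iterated integrals along $\delta$ span $\mathcal H_n$, and $\dim\mathcal H_n=D_n$. Moreover, the $P_n$ generate $\mathrm{MT}(\mathcal O)$.*

*Proof.* The module $\mathbb Z_p[\text{paths}]/I^{n+1}$ is a Galois-stable lattice in $(P_n)_B\otimes\mathbb Q_p$. Independence modulo $p$ implies independence over $\mathbb Q_p$. So $\mathbb Q_p[G_E]\delta$ has dimension at least $\sum_{j\le n}D_j$ in this space.

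Applying $\mathrm{ev}_\xi$ shows that the kernel of $f\mapsto[P_n,\delta,f]$ annihilates $\tau(\mathbb Q_p[G_E]\delta)$. This map therefore has rank at least $\sum_{j\le n}D_j$. Its image lies in $\bigoplus_{j\le n}\mathcal H_j$, so Lemma 1 forces equality everywhere, including in (1).

Finally, an element of $\mathbb G_m\ltimes\mathcal U$ acting trivially on all $P_n$ lies in $\mathcal U$. By equality in (1), it fixes every function on $\mathcal U$, and so is trivial. ∎

The next lemma is a case of the explicit formula for $\ell$-adic polylogarithms [NW].

**Lemma 4.** *Let $C=\mathbb P^1\setminus\{0,1,\infty\}$, and let $\delta$ run from $\vec{01}$ to a point $z$ or to $\vec{10}$. Let $w$ be the value of $t^{1/p}$ at the end of $\delta$, and suppose that $g$ fixes $\zeta$ and $w$. For $j=2,3$, the coefficient of $(y_0-1)^{j-1}(y_1-1)$ in $\phi_\delta$ is*
$$\sum_{i=1}^{p-1}\binom{i}{j-1}\kappa_g(1-\zeta^iw).$$
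*For the endpoint $\vec{10}$ we take the straight path, so that $w=1$.*

*Proof.* Lift $\delta$ to the cover $C'=\mathbb G_m\setminus\mu_p\to C$, $t\mapsto t^p$. Then $\phi_\delta$ is the cocycle of the lifted path and lies in $\pi_1(C')$. This group is free on $y_0^p$ and the loops $y_0^iy_1y_0^{-i}$ around $\zeta^{-i}$, for $0\le i<p$. By (3) on $C'$, the exponent of the $i$-th loop is $\kappa_i=\kappa_g(1-\zeta^iw)$ modulo $p$, for $i\ne0$.

Let $J$ be the two-sided ideal generated by $y_1-1$. Modulo $J^2+I^p$, the image of $\pi_1(C')$ is elementary abelian and $y_0^p\equiv1$. So
$$\phi_\delta\equiv1+\sum_i\kappa_i\,y_0^i(y_1-1)y_0^{-i}.$$
Expand in powers of $y_0-1$. The term $i=0$ does not contribute to the stated coefficients. ∎

## 4. Two elements of the decomposition group at $p$

Write $z\mapsto\bar z\in\mathbb F_p$ for reduction at the prime of $\mathcal O$ above $p$. The minimal polynomial of $\eta$ is congruent to $(X-\bar\eta)^d$, with $\bar\rho=2$ and $\bar\gamma=5$. Hence there is a well-defined homomorphism
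$$\ell:\mathcal O^\times\to\mathbb F_p,\qquad \ell(P(\eta))=P'(\bar\eta)/P(\bar\eta)\quad(P\in\mathbb Z[X]).$$
Call $z\in\mathcal O$ an *exceptional unit* if both $z$ and $1-z$ are units. For such $z$, put
$$r_k(z)=\ell(z)\,R_{p-k}(\bar z),\qquad\text{where}\quad R_m(X)=\Big(X\frac{d}{dX}\Big)^m\frac{X}{1-X}.$$
Also put $\epsilon_j(w)=\prod_{i=1}^{p-1}(1-\zeta^iw)^{i^{j-1}}$.

**Proposition 5.** *There are $g_2,g_3\in G_E$, fixing $\zeta$ and all $p$-th roots of units of $\mathcal O$, with the following property. Whenever $z=w^p$ is an exceptional unit,*
$$\kappa_{g_2}(\epsilon_2(w))=r_2(z),\qquad\kappa_{g_3}(\epsilon_2(w))=0,\qquad\kappa_{g_3}(\epsilon_3(w))=2r_3(z).$$

*Proof.* We use logarithmic differentials, in the manner of Kummer and Fontaine. Embed $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_p$. Put $K_0=\mathbb Q_p(\zeta)$, $\lambda=\zeta-1$ and $K=K_0(\sqrt[p]{\mathcal O^\times})$. Let $A$ be the ring of integers of $K$, $\mathfrak n$ its maximal ideal, and $\mathfrak D$ the different of $K/K_0$.

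*Step 1: $\mathfrak D$ strictly divides $p$.* Every $z\in\mathcal O^\times$ satisfies $z^{p-1}\equiv1\pmod{\lambda^2}$. So the conductor exponent of $K_0(z^{1/p})/K_0$ is at most $p-1$ [FV, III §2].

By the conductor–discriminant formula, the $\lambda$-adic valuation of $\mathfrak D$ is the average of the conductor exponents of the characters of $\mathrm{Gal}(K/K_0)$. The trivial character contributes 0. The average is therefore less than $p-1$, which is the valuation of $p$.

*Step 2: differentials.* The module $\Omega=\Omega_{A/\mathbb Z_p}$ is cyclic, with annihilator the absolute different [Se, III §7]. Its submodules are therefore determined by their annihilators. Since $\Omega/A\,d\lambda=\Omega_{A/\mathbb Z_p[\zeta]}$, we have
$$A\,d\lambda=\mathfrak D\,\Omega,\qquad\mathrm{Ann}(d\lambda)=\lambda^{p-2}A.$$
By Step 1, $d\lambda\notin p\Omega$.

The element $\rho-2$, respectively $\gamma-5$, is $\lambda^2$ times a unit of $\mathbb Z_p[\zeta]$. So $d\eta$ is a unit times $\lambda\,d\lambda$.

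Put $\theta=\eta\,d\log\eta^{1/p}$, so that $p\theta=d\eta\ne0$. Then $\lambda\,d\lambda\in p\Omega$ and $\mathrm{Ann}(\theta)=p\lambda^{p-3}A$. It follows that the $p$-torsion of $\Omega$ is $\lambda^{p-3}A\theta$. It also follows that $\lambda^{p-2}\theta$ and $d\lambda$ generate the same submodule. Hence
$$\theta_j:=\lambda^{p-j}\theta\ne0\quad\text{in }\Omega/p\Omega\qquad(j=2,3).$$

If $w^p=z=P(\eta)$ is a unit, then $p$ kills $d\log w-(P'(\eta)/P(\eta))\,\theta$. Consequently
$$d\log w\equiv\ell(z)\,\theta\pmod{\lambda A\theta}.\tag{4}$$

*Step 3: the differential of $\epsilon_j$.* In $A/p$ we have $\lambda^{p-1}=0$. Let $h\equiv\lambda\pmod{\lambda^2}$ be the truncated logarithm of $1+\lambda$. Since $1-w$ is a unit, Taylor expansion gives
$$R_0(\zeta^iw)=\sum_{m\le p-2}R_m(w)\frac{(ih)^m}{m!}.$$
For $e>0$, the sum $\sum_i i^e$ is $-1$ if $p-1$ divides $e$, and $0$ otherwise. Therefore, for $2\le j\le4$,
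$$\sum_i i^{j-1}R_0(\zeta^iw)=-R_{p-j}(w)\frac{h^{p-j}}{(p-j)!}.\tag{5}$$
For $j=2,3$ we have
$$d\log\epsilon_j(w)=-\sum_i i^{j-1}R_0(\zeta^iw)\,(d\log w+i\,d\log\zeta).$$
By (5), the part involving $d\log\zeta$ is a multiple of $\lambda^{p-j-1}d\lambda$, which lies in $p\Omega$. Since $w\equiv\bar z\pmod{\mathfrak n}$, equations (4) and (5) give, in $\Omega/p\Omega$,
$$d\log\epsilon_j(w)\equiv\frac{r_j(z)}{(p-j)!}\,\theta_j\pmod{\mathfrak n\theta_j}.$$

*Step 4: Kummer duality.* For $k=2,3$, choose an $\mathbb F_p$-linear form on $\Omega/p\Omega$ that kills $\mathfrak n\theta_k$ and takes the value $(k-1)!\,(p-k)!$ on $\theta_k$. Its composite with $d\log$ is a homomorphism $A^\times\to\mathbb F_p$, which extends to $K^\times$. By Kummer duality it equals $\kappa_{g_k}$ for some $g_k\in G_K$.

Since $\theta_2\in\mathfrak n\theta_3$, the images of these elements in $G_E$ have the required properties. ∎

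A Lie polynomial of degree $j\le3$ in $e_0,e_1$ is determined by its coefficients of $e_0^{j-1}e_1$ and $e_1^{j-1}e_0$. Lemma 4 gives the first coefficient, and the symmetry $t\mapsto1-t$ will give the second.

**Proposition 6.** *Let $C=\mathbb P^1\setminus\{0,1,\infty\}$ and $g=g_k$, with $k=2$ or $3$.*

1. *For any path between good tangential base points, $\phi\equiv1\pmod{I^{4}}$.*
2. *For any path from a good tangential base point to an exceptional unit $z$, $\phi\equiv1+u\pmod{I^{k+1}}$. Here $u$ is the Lie polynomial of degree $k$ whose coefficients of $e_0^{k-1}e_1$ and $e_1^{k-1}e_0$ are $r_k(z)$ and $r_k(1-z)$.*

*Proof.* In both cases the term of degree 1 vanishes by (3).

(1) By (2) and the Möbius symmetries of $C$, two kinds of path suffice.

For a path inside one punctured tangent space, $\phi$ is a power of the local loop. The exponent is divisible by $p$, because $g$ fixes the $p$-th roots of units. So $\phi\equiv1\pmod{I^p}$.

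For the straight path from $\vec{01}$ to $\vec{10}$, pair $i$ with $p-i$ in $\epsilon_j(1)$, and note that $p$ divides $\sum_{i<p/2}i^2=(p^3-p)/24$. Modulo $p$-th powers in $\mathbb Q(\zeta)$, this shows that $\epsilon_2(1)$ is trivial and that $\epsilon_3(1)$ is a unit of $\mathcal O$. So both coefficients in Lemma 4 vanish. The map $t\mapsto1-t$ reverses the path and swaps $e_0$ and $e_1$. Hence the terms of degree 2 and 3 vanish in turn.

(2) By part (1) and formula (2), the lowest term in degrees $\le3$ depends only on $z$. Compute its first coefficient from $\vec{01}$, and its second from $\vec{10}$ using the coordinate $1-t$. Lemma 4 and Proposition 5 give the stated values. For $k=3$ they also show that the term of degree 2 vanishes. ∎

Finally, $\mathcal O^\times/p$ injects into $\mathbb Q(\zeta)^\times/p$. So every homomorphism $\mathcal O^\times\to\mathbb F_p$ equals $\kappa_g$ for some $g$ fixing $\zeta$. Choose $g_1$ with $\kappa_{g_1}=\ell$ on $\mathcal O^\times$.

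## 5. Proof of Theorem A

Let $p=5$, $C=\mathbb P^1\setminus\{0,1,\infty\}$, $a=e_0$ and $b=e_1$. Let $\delta$ be the straight path from $\vec{01}$ to $z$, and let $\delta_1$ be the straight path to $\vec{10}$.

By (3), Proposition 6 and Lemma 2, each $g_k-1$, for $k=1,2,3$, induces left multiplication by an element $u_k$. We have $\ell(\rho)\ne0$ and
$$R_2(X)=\frac{X(1+X)}{(1-X)^3},\qquad R_3(X)=\frac{X(1+4X+X^2)}{(1-X)^4}.$$
In $\mathbb F_5$ this gives $R_3(2)=1$, $R_2(2)=-1$ and $R_2(-1)=0$. So for $z=\rho$, up to nonzero scalars,
$$u_1=a+2b,\qquad u_2=[a,b],\qquad u_3=[a,[a,b]].$$
For $z=\rho^2=1-\rho$, the letters $a$ and $b$ are swapped.

In either case, $u_3$ and $[u_1,u_2]$ span the Lie polynomials of degree 3. So $S$ contains the algebra generated by $u_1$, $[a,u_1]$ and $[a,[a,u_1]]$.

Let $N=Ta+Ta^3T$. The words outside $N$ are
$$m_{\mathbf k}=a^{k_1-1}b\cdots a^{k_r-1}b,\qquad k_i\in\{1,2,3\},$$
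and there are $D_n$ of them in degree $n$.

The product $\prod_i\mathrm{ad}(a)^{k_i-1}(b)$ equals $m_{\mathbf k}$ plus lexicographically later words, where $a<b$. These products therefore span $T/N$. The automorphism $a\mapsto a$, $b\mapsto u_1$ preserves $N$ and carries them into $S$. Hence
$$S+N=T.\tag{6}$$
In particular $\dim S_n\ge D_n$, so Lemma 3 applies.

**The basis.** Let $N_B$ and $m_{\mathbf k,B}$ be obtained by substituting $y_0-1$ and $y_1-1$ for $a$ and $b$, with coefficients in $\mathbb Z_5$. By (6) and Nakayama's lemma,
$$\mathbb Z_5[G_E]\,\delta+\delta N_B=\mathbb Z_5[\text{paths}]/I^{n+1}.$$
So for each $\mathbf k$ of weight $n$ there is $\xi\in\mathbb Z_5[G_E]$ with $\xi\delta\equiv\delta\,m_{\mathbf k,B}\pmod{\delta N_B}$.

By (F2), $\tau$ is multiplicative and $\tau(y_0)=\exp(a)$. Hence $\tau(\delta N_B)$ involves only words that end in $a$ or contain $a^3$. Also $\tau(\delta\,m_{\mathbf k,B})=m_{\mathbf k}$ in degrees $\le n$. It follows that
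$$\mathrm{ev}_\xi\,\mathrm{Li}^{\mathfrak m}_{\mathbf k'}(z)=\begin{cases}\pm1&\text{if }\mathbf k'=\mathbf k,\\0&\text{otherwise,}\end{cases}\tag{7}$$
for all $\mathbf k'$ of weight $\le n$ with entries $\le3$. These periods are thus linearly independent. By Lemma 1 they form a basis.

**Integrality.** By (7), $\mathrm{ev}_\xi$ kills $\mathcal H_j$ for $j<n$. On $\mathcal H_n$ it is, up to sign, the $\mathbf k$-th coordinate.

Let $\delta'$ be the path that defines the MLVs. Then $\tau(\xi\delta')$ vanishes in degrees below $n$. Its part of degree $n$ is therefore the leading term of the integral vector $\xi\delta'$, and has coefficients in $\mathbb Z_5$. So the coordinates of every MLV lie in $\mathbb Q\cap\mathbb Z_5$. ∎

## 6. Proof of Theorem B

Let $p=7$ and $\beta=1-\gamma$. The cyclotomic units $\gamma$ and $\beta$ are fundamental units. From $\gamma^3-\gamma^2-2\gamma+1=0$ we obtain
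$$(z_1,z_2,z_3,z_4)=(\gamma^2,\ \beta^2,\ \gamma^2/\beta,\ \gamma),$$
$$(1-z_1,\,1-z_2,\,1-z_3,\,1-z_4)=(\gamma/\beta,\ \beta^2/\gamma,\ \gamma^2/\beta^2,\ \beta),$$
and
$$\begin{aligned}z_2-z_1&=\gamma^2\beta,&z_3-z_1&=\gamma^3/\beta,&z_4-z_1&=\gamma\beta,\\ z_3-z_2&=\gamma^3\beta,&z_4-z_2&=\gamma\beta^2,&z_4-z_3&=\gamma^3.\end{aligned}$$
All of these are units, so motivic MWVs lie in $\mathcal H_n$.

Put $\mu=z_3/z_2=\gamma^2/\beta^3$, so that $\mu-1=\gamma^3/\beta$. Let $C=\mathbb P^1\setminus\{0,1,\mu,\infty\}$, and let $\delta$ be the straight path from $\vec{01}$ to $z=z_3$. These data are good.

After the substitution $t=z_3x$, the convergent iterated integrals along $\delta$ are the $\{z_2,z_3\}$-values. By the shuffle product, the remaining ones are polynomials in these and in $\log z_3$. Since $z_3^2=(1-z_3)^3(1-z_2)^2$, they too are combinations of $\{z_2,z_3\}$-values. By Lemma 3, it remains to prove that $\dim S_n\ge D_n$.

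Write $a,b,c$ for $e_0,e_1,e_\mu$. We will use the basis
$$X=a+b+c,\qquad Y=2a+4b+c,\qquad Z=4a+2b+c.$$

### Three left multiplications

We have $\ell(\gamma)=3$ and $\ell(\beta)=2$. Hence
$$\ell(\mu)=\ell(1-\mu)=0,\qquad\big(\ell(z),\,\ell(z-1),\,\ell(z-\mu)\big)=(4,2,1).\tag{8}$$
The vanishing in (8) is the reason for this choice of curve. By (3) and Lemma 2, $g_1-1$ induces left multiplication by $u_1=Z$.

A Lie polynomial of degree $\le3$ in $a,b,c$ is determined by its images under the four maps that fill in one puncture. Indeed, setting $a$, $b$ or $c$ to zero detects everything except $[a,[b,c]]$ and $[b,[c,a]]$. These two stay independent when $c=-a-b$.

Identify each three-punctured curve with $\mathbb P^1\setminus\{0,1,\infty\}$ by a Möbius map. The filled puncture goes to a point of the anharmonic orbit of $\mu$, on which $r_2$ and $r_3$ vanish by (8).

Proposition 6 and formula (2) now give two conclusions for $k=2,3$. First, $\phi_{\delta_q}\equiv1\pmod{I^{k+1}}$ for every $q$, so $g_k-1$ induces left multiplication by some $u_k$. Second, each image of $u_k$ is computed from the image of $z$ alone.

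Here $\bar z=-1$ and $\bar\mu=3$. In $\mathbb F_7$,
$$R_5(-1)=5,\qquad R_4(-1)=0,\quad R_4(2)=4,\quad R_4(3)=6,\quad R_4(5)=1.$$
For $(i,j)=(0,1),(1,\mu),(\mu,0)$, the coordinate $x=(z-i)/(j-i)$ has $\bar x=-1$. It satisfies $\ell(x)=\ell(z-i)$ and $\ell(1-x)=\ell(z-j)$. This gives the following coefficients.

| element | words | coefficients |
|---|---|---|
| $u_2$ | $ab,\ bc,\ ca$ | $6,\ 3,\ 5$ |
| $u_3$ | $aab,\ bbc,\ cca$ | $0,\ 0,\ 0$ |
| $u_3$ | $bba,\ ccb,\ aac$ | $1,\ 4,\ 2$ |

When $\infty$ is filled in, the coordinate is $x=z(1-\mu)/(z-\mu)$. It has $\bar x=3$, $\ell(x)=3$ and $\ell(1-x)=1$. So after setting $c=-a-b$, the coefficients of $aab$ and $bba$ in $u_3$ are $4$ and $1$.

The unique Lie polynomials with these coefficients are
$$u_2=3[Z,X],\qquad u_3=2[X,[X,Z]]+[Y,[Y,X]]-[Z,[Z,Y]].$$
To check this, note that for linear $U,W$ the coefficient of $e_ie_ie_j$ in $[U,[U,W]]$ is $U_i(U_iW_j-W_iU_j)$.

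### A fourth operator

Choose $g_0$ with $\kappa_{g_0}(\gamma)=2$ and $\kappa_{g_0}(\beta)=3$. By (3) and Lemma 2, $g_0-1$ induces $V(m)=u_0m+D(m)$, where
$$u_0=a+5b+4c=X-Y+4Z,\qquad Da=0,\quad Db=[b,c],\quad Dc=[c,2a+3b].$$
The derivation $\partial=\mathrm{ad}(u_0)+D$ satisfies
$$\partial X=2[Y,X],\qquad\partial Y=4[Z,X],\qquad\partial Z=5[Y,Z].$$

The commutator of $V$ with left multiplication by $u$ is left multiplication by $\partial u$. So $S$ contains all the elements
$$(\partial^{n_1}u_{k_1})\cdots(\partial^{n_r}u_{k_r})\,V^m(1),\qquad k_i\in\{1,2,3\},\quad n_i,m,r\ge0.\tag{9}$$
Counted by degree, they have generating function
$$\frac1{1-t}\Big(1-\frac{t+t^2+t^3}{1-t}\Big)^{-1}=\frac1{1-2t-t^2-t^3}.$$
It remains to show that they are linearly independent.

Put $X_n=\mathrm{ad}(Y)^nX$ and $Z_n=\mathrm{ad}(Y)^nZ$. By Lazard elimination, these elements freely generate an algebra $T'$, and $T=\bigoplus_mT'Y^m$.

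Up to nonzero scalars, the parts of highest $Y$-degree of $\partial^nu_1$, $\partial^nu_2$ and $\partial^nu_3$ are respectively
$$Z_n,\qquad\sum_i\binom ni2^i5^{n-i}[X_i,Z_{n-i}],\qquad X_{n+2}.$$
Since $V(f)=\partial f+fu_0$, the part of highest $Y$-degree of $V^m(1)$ is $(-Y)^m$.

Order the words of $T'$ by length and then lexicographically, with $X_0$ the largest letter. The three displayed elements have leading words $Z_n$, $X_0Z_n$ and $X_{n+2}$. These words form a prefix code, so distinct products (9) have distinct leading terms. The elements (9) are therefore independent, and $\dim S_n\ge D_n$. ∎

## 7. Proof of Corollary C

**(1)** Apply the period map to Theorem A.

**(2)** Up to a rational factor, each ladder of [B1, §5.1] has the form
$$L_n=\sum_mc_m\,m^{1-n}\,\mathrm{Li}_n(\rho^m).$$
The rational numbers $c_m$ do not depend on $n$, and $\sum_m c_m\,(1-\rho^m)$, read in $E^\times\otimes\mathbb Q$, is a multiple of the class of $\rho$. For example, $1-\rho^6=4\rho^3$ and $1-\rho^3=2\rho^2$ give the ladder $\mathrm{Li}_n(\rho^6)-2^n\mathrm{Li}_n(\rho^3)$. We prove the assertion for every ladder of this form.

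By the coproduct formula for polylogarithms [G], the unipotent motivic Galois group of $E$ coacts by
$$\Delta L_n^{\mathfrak m}=\sum_{j=0}^{n-1}L^{\mathfrak m}_{n-j}\otimes\frac{(\log^{\mathfrak u}\rho)^j}{j!}+1\otimes L_n^{\mathfrak u}.$$
So $1,L_1^{\mathfrak m},\dots,L_n^{\mathfrak m}$ span a representation. Its extension classes between adjacent weights are rational multiples of the class of $\rho$. By (F1) it belongs to $\mathrm{MT}(\mathcal O)$.

Since $L_n^{\mathfrak m}$ is real and effective, it lies in $\mathcal H_n$, and Theorem A applies.

**(3)** We follow [SZ, Proposition 2.2]. Put $y=t(1-t)$ and
$$F_s(t)=\sum_{k\ge1}(-1)^k\,\partial_x^n\big(y^xx^{1-s}\big)\big|_{x=k}.$$
By the beta integral and the symmetry $t\mapsto1-t$, the series equals $\int_0^1F_s(t)\,dt/t$. We have $F_s(0)=0$ and
$$dF_{s+1}=F_s\,d\log y,\qquad dF_2=-\log^ny\;d\log(1+y).$$

Now $1+y=(\rho^{-1}-t)(t+\rho)$. So the series is a combination of iterated integrals along $[0,1]$, each with poles in $\{0,1,\rho^{-1},\infty\}$ or in $\{0,1,-\rho,\infty\}$. Both configurations are good, so the series is the period of an element of $\mathcal H_{n+s}$. Theorem A applies.

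**(4)** All the required differences are units. This follows from the list in §6, together with
$$1-2z_2=\beta^3/\gamma,\qquad1-2z_4=\gamma^2\beta,\qquad1-z_2-z_4=\gamma\beta.$$
So the motivic values lie in $\mathcal H_n$, and Theorem B applies. ∎
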